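\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\zed}{\mathbb{Z}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Braids, Young Diagrams and the Geography of Legendrian Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mountain range of a knot is the set of pairs $(tb,r)$ attained by
its Legendrian representatives in the standard contact $S^3$. We
determine exactly which sets are mountain ranges. Four classical
necessary conditions turn out to be sufficient, and every set
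satisfying them is the mountain range of infinitely many prime knots.
The proof encodes an arbitrary symmetric Young diagram in the conjugacy
class of a braid.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Wu}, H. Wu used the Khovanov-Rozansky cohomologies to bound
$tb+|r|$ for Legendrian knots in the standard contact $S^3$, where $tb$
is the Thurston-Bennequin number and $r$ is the rotation number. His
inequalities sharpen the HOMFLY bound of \cite{FW,Mo}. In \cite{Ng},
L. Ng obtained a bound for $tb$ from the Khovanov homology. Like
Bennequin's inequality \cite{Ben}, these results are restrictions on
the \emph{mountain range}
\[
\M(K)=\{(tb(L),r(L))~|~L \text{ is a Legendrian knot of type } K\}
\]
of an oriented knot type $K$. Here we find all the sets that occur as
mountain ranges.

\begin{definition}
A non-empty set $\M\subset\zed^2$ is \emph{admissible} if
\begin{enumerate}
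\item $t+r$ is odd for all $(t,r)\in\M$;
\item $(t,r)\in\M$ implies $(t-1,r+1),(t-1,r-1)\in\M$;
\item $(t,r)\in\M$ implies $(t,-r)\in\M$;
\item $t+|r|$ is bounded above on $\M$.
\end{enumerate}
\end{definition}

Every mountain range is admissible. Indeed, (1) is the usual parity
relation, (2) comes from stabilization, (3) comes from the
contactomorphism $(x,y,z)\mapsto(x,-y,-z)$, and (4) is Bennequin's
inequality. Our main result is the converse.

\begin{theorem}\label{main}
Every admissible set is the mountain range of infinitely many prime
knots.
\end{theorem}

Call $(t,r)\in\M$ a \emph{summit} if neither of $(t+1,r\pm1)$ is in
$\M$. Mountain ranges are known for the unknot \cite{EF}, torus knots
\cite{EH1}, twist knots \cite{ENV}, connected sums of these \cite{EH2}
and many satellites \cite{EH3,EV}. See also the conjectural atlas
\cite{CN}. For the first four of these families, all summits have
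maximal $tb$. J. Etnyre and K. Honda found in \cite{EH3} Legendrian
knots of non-maximal $tb$ that do not destabilize, but these have the
same classical invariants as stabilizations of maximal representatives,
and so give no new summit. By Theorem \ref{main}, summits can be placed
anywhere that (1)--(4) allow. The next corollary gives two instances.
In it, $\overline{tb}$ and $\overline{sl}$ are the maxima of $tb$ and
$tb+|r|$, which are the quantities estimated in \cite{Ng} and \cite{Wu}.

\begin{corollary}
\begin{enumerate}
\item For every $k\geq1$, there is a prime knot whose mountain range
has summits at exactly $k$ different heights.
\item Let $t_1<t_0<\ell$ be integers with $t_0$ and $\ell$ odd. There
is a prime knot with $\overline{tb}=t_0$ and $\overline{sl}=\ell$, all
of whose Legendrian representatives with $tb=t_0$ have $r=0$, and all
of whose Legendrian representatives with $tb+|r|=\ell$ have
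$tb\leq t_1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to the smallest admissible set containing the
points $(1-j,3j)$ for $0\leq j<k$, and to the smallest one containing
$(t_0,0)$ and $(t_1,\ell-t_1)$.
\end{proof}

We deduce Theorem \ref{main} from a statement about the braid group
$\B_n$. Write $w(\beta)$ for the writhe of $\beta\in\B_n$, write
$\nat=\{0,1,2,\dots\}$, and put
\[
S=\sigma_1^{-1}\sigma_2^{-1}\cdots\sigma_{n-1}^{-1},\qquad
Z=\sigma_{n-1}^{-1}\cdots\sigma_2^{-1}\sigma_1^{-1}.
\]

\begin{definition}
A \emph{$(p,q)$-word} is a word in the letters
$\sigma_1,\dots,\sigma_{n-1},S,Z$, with no inverses, in which $S$
occurs $p$ times and $Z$ occurs $q$ times. For $\beta\in\B_n$, let
$U(\beta)\subset\nat^2$ be the set of pairs $(p,q)$ such that some
$(p,q)$-word represents a conjugate of $\beta$.
\end{definition}

A \emph{Young diagram} is a finite, possibly empty, set $\lambda$ of
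pairs of positive integers such that $(i,j)\in\lambda$, $1\leq i'\leq i$
and $1\leq j'\leq j$ imply $(i',j')\in\lambda$. It is \emph{symmetric}
if it is invariant under $(i,j)\mapsto(j,i)$. Set
\[
U_\lambda=\{(p,q)\in\nat^2~|~(p+1,q+1)\notin\lambda\}.
\]

\begin{theorem}\label{braids}
For every symmetric Young diagram $\lambda$, there are integers $n$ and
$w_0$ with the following property. If $w\geq w_0$ and
$w\equiv n-1 \pmod 2$, then there is a pseudo-Anosov braid
$\beta\in\B_n$ of writhe $w$, whose closure is connected, such that
$U(\beta)=U_\lambda$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\M$ be admissible, and let $\ell$ be the maximum of $t+|r|$ on
$\M$. By (1) and (4), $\ell$ is odd and
\[
\M=\{(\ell-p-q,\,q-p)~|~(p,q)\in U\}
\]
for a unique $U\subset\nat^2$. By (2) and (3), $U$ is closed under
increasing either coordinate and under exchanging the coordinates. By
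the choice of $\ell$, it meets both axes. So $U=U_\lambda$ for a
symmetric Young diagram $\lambda$.

Take $n$ from Theorem \ref{braids}. For all large $k$, that theorem
gives a braid $\beta$ of writhe $\ell+(2k+1)n^2$ with $U(\beta)=U$. Let
$K$ be the satellite, with pattern $\beta$, of the connected sum $J_k$
of $k$ figure-eight knots, framed as in Proposition \ref{satellite}. By
that proposition, $\M(K)=\M$.

Since $\beta$ is pseudo-Anosov, the complement of its closure in the
solid torus is hyperbolic. It is therefore the JSJ piece of the exterior
of $K$ that contains the boundary. For a composite knot this piece is
Seifert fibered \cite{Bu}, so $K$ is prime. The remaining pieces make up
the exterior of $J_k$, so different values of $k$ give different knots.
\end{proof}

The idea behind Theorem \ref{braids} is simple. The letters $S$ and $Z$
stand for the two kinds of zigzag in a Legendrian front. Each negative
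crossing needs either an $S$ on its rising strand or a $Z$ on its
falling strand. If the negative crossings are arranged as the boxes of
$\lambda$, then choosing zigzags amounts to covering $\lambda$ by rows
and columns. The difficulty is that a conjugate of the braid might be
cheaper. We exclude this by surrounding the negative crossings with high
powers of a positive pseudo-Anosov braid.

Our results concern the classical invariants only. They do not count the
Legendrian knots with given $tb$ and $r$, and they leave open the
conjecture in \cite{Wu} that the transversal invariants $\psi_n$ are
non-classical. Also, all of our knots are satellites. We expect that
this is not necessary.

\begin{conjecture}
Every admissible set is the mountain range of a hyperbolic knot.
\end{conjecture}

Section \ref{review} collects the known results that we use and computes
the mountain range of a braided satellite from $U(\beta)$. That
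reduction is essentially due to J. Etnyre and V. V\'ertesi \cite{EV}. In
Section \ref{construction}, we construct the braids and show that
$U_\lambda\subset U(\beta)$. In Section \ref{conjugates}, we study words
representing their conjugates and prove the opposite inclusion.

\section{Legendrian Braids}\label{review}

\subsection{Fronts of braid words}
Braids are read from left to right, and positions are numbered from the
bottom. The falling strand is on top in $\sigma_i$, and the rising
strand is on top in $\sigma_i^{-1}$. So, in $S$, the bottom strand rises
over all the others, and, in $Z$, the top strand falls under all the
others. We call this strand the \emph{moving strand} of the letter.

Let $V$ be the solid torus $J^1(S^1)$ with its standard contact
structure. Assign to $\sigma_i$ the front with one crossing and no
cusps. Assign to $S$ the front in which the bottom strand turns back at
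a cusp, climbs to the left across the other $n-1$ horizontal strands,
and turns again at a second cusp. Assign to $Z$ the same front upside
down. Concatenating these fronts and closing up, we get from a
$(p,q)$-word $W$ a Legendrian link $P_W\subset V$, which is smoothly the
closure of the braid $W$. Counting crossings and cusps gives
\begin{equation}\label{pattern}
tb(P_W)=w(W)-p-q,\qquad r(P_W)=q-p.
\end{equation}

\begin{theorem}[{\cite[Theorem 4.3]{EV}}]\label{blocks}
A Legendrian knot in $V$ that is smoothly isotopic to a closed $n$-braid
is Legendrian isotopic to $P_W$ for some word $W$ in
$\sigma_1,\dots,\sigma_{n-1},S,Z$.
\end{theorem}

\subsection{Uniformly thick companions}
A knot type $J$ is \emph{uniformly thick} if every solid torus in $S^3$
whose core has type $J$ can be thickened to a standard neighborhood of a
Legendrian representative of $J$ with maximal $tb$.

\begin{theorem}[\cite{CM}, {\cite[Theorem 1.4]{EH3}}]\label{thick}
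The figure-eight knot is uniformly thick. A connected sum of uniformly
thick knots is uniformly thick.
\end{theorem}

Let $J_k$ be the connected sum of $k\geq1$ figure-eight knots. The
HOMFLY bound \cite{FW,Mo} gives $tb+|r|\leq-2k-1$ for $J_k$. A connected
sum of Legendrian figure-eight knots with $tb=-3$ has $tb=-2k-1$. Thus
$\overline{tb}(J_k)=-2k-1$, and every representative with this value of
$tb$ has $r=0$.

\begin{proposition}\label{satellite}
Let $\beta\in\B_n$ have connected closure. Let $K$ be the satellite of
$J_k$ with this closure as pattern, formed using the framing $-2k-1$.
Then
\[
\M(K)=\{(w(\beta)-(2k+1)n^2-p-q,\;q-p)~|~(p,q)\in U(\beta)\}.
\]
\end{proposition}
\begin{proof}
Let $L_0$ be a Legendrian representative of $J_k$ with maximal $tb$.
Identify a standard neighborhood of $L_0$ with $V$, so that the product
framing is the contact framing $-2k-1$. A Legendrian knot $P\subset V$
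of winding number $n$ then becomes a Legendrian knot in $S^3$ with
\[
tb=n^2\,tb(L_0)+tb(P),\qquad r=n\,r(L_0)+r(P)=r(P);
\]
see \cite{EV}. If $W$ represents a conjugate of $\beta$, then the image
of $P_W$ has type $K$. By \eqref{pattern}, every listed pair lies in
$\M(K)$.

Conversely, let $L$ be a Legendrian knot of type $K$. It lies in a solid
torus with core of type $J_k$, where it is smoothly the closure of
$\beta$ with respect to the framing $-2k-1$. By Theorem \ref{thick}, we
can thicken this solid torus to a standard neighborhood of some $L_0$ as
above. By Theorem \ref{blocks}, $L$ is Legendrian isotopic in that
neighborhood to some $P_W$. Braids whose closures are isotopic in the
solid torus are conjugate \cite[Theorem 2.1]{KT}. So $W$ represents a
conjugate of $\beta$, and $(tb(L),r(L))$ is one of the listed pairs.
\end{proof}

\subsection{Crossing numbers and positive braids}
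We label the strands of $g\in\B_n$ by their starting positions. For a
pair $E=\{a,b\}$ of labels, let $\theta_E(g)$ be the signed number of
crossings between these two strands. Then
\[
\theta_E(gh)=\theta_E(g)+\theta_{E'}(h),
\]
where $E'$ is the pair of positions at which the two strands leave $g$.
They leave $g$ in their original vertical order if and only if
$\theta_E(g)$ is even. We call $E$ \emph{adjacent} if $|a-b|=1$, and
\emph{distant} otherwise.

Let $\Delta$ be the positive half twist. Its square generates the
center, and $\theta_E(\Delta^2)=2$ for all $E$. Write $g\preceq h$ if
$g^{-1}h$ is positive. This is a left-invariant lattice order
\cite{EM,KT}, and we denote its meet by $\wedge$. The braids $h$ with
$1\preceq h\preceq\Delta$ are the \emph{positive permutation braids},
that is, the positive braids in which any two strands cross at most
once. There is exactly one for each permutation.

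\subsection{The curve graph}
Let $n\geq5$, and let $X$ be the curve graph of the disk with $n$
punctures, with metric $d$ and a base vertex $o$. The group
$\B_n/\langle\Delta^2\rangle$ acts on $X$ by isometries. We use the
following facts.

\begin{enumerate}
\item[(C1)] $X$ is Gromov hyperbolic. A braid $g$ is pseudo-Anosov if
and only if $s\mapsto g^so$ is a quasi-geodesic \cite{MM}.
\item[(C2)] Let $Q$ be pseudo-Anosov. For every $R$, there is an $N>0$
such that only finitely many elements of $\B_n/\langle\Delta^2\rangle$
move both $o$ and $Q^No$ by at most $R$. This is the WPD property
\cite{BF}. As a standard consequence, $Q$ and $gQg^{-1}$ have no common
fixed point in $\partial X$, unless they have a common non-zero power
modulo $\Delta^2$.
\item[(C3)] For every $\kappa_0$, there are $M_0$ and $\kappa$ such that
a sequence in $X$ that is a $(\kappa_0,\kappa_0)$-quasi-geodesic on
every interval of length $M_0$ is a $(\kappa,\kappa)$-quasi-geodesic
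\cite[Chapter 3]{CDP}.
\item[(C4)] Let $(y_s)_{s\in\zed}$ be a $(\kappa,\kappa)$-quasi-geodesic.
For a vertex $y$, let $\pi(y)$ be the least $s$ that minimizes
$d(y,y_s)$. There is a positive integer $R$, depending only on $\kappa$
and $X$, such that $|\pi(y)-\pi(y')|\leq R\,d(y,y')$ for all vertices
$y,y'$, and such that every geodesic from $y$ to $y'$ passes within $R$
of $y_s$ whenever $\pi(y)+R\leq s\leq\pi(y')-R$.
\end{enumerate}
Statement (C4) is the usual description of nearest point projection in a
hyperbolic space. It follows from the Morse lemma and the thinness of
quadrilaterals.

\section{The Braids Associated to a Young Diagram}\label{construction}

Fix a symmetric Young diagram $\lambda$ and an integer $m\geq1$ with
$\lambda\subset\{1,\dots,m\}^2$. Let $\lambda_i$ be the length of the
$i$-th row, so $(i,j)\in\lambda$ if and only if $j\leq\lambda_i$. Put
$n=8m+3$.

For $1\leq i\leq j\leq n$, define
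\begin{align*}
S_{i,j}&=\sigma_i^{-1}\cdots\sigma_{j-1}^{-1}
=(\sigma_{i-1}\cdots\sigma_1)\,S\,(\sigma_{n-1}\cdots\sigma_j),\\
Z_{i,j}&=\sigma_{j-1}^{-1}\cdots\sigma_i^{-1}
=(\sigma_j\cdots\sigma_{n-1})\,Z\,(\sigma_1\cdots\sigma_{i-1}).
\end{align*}
The right hand sides are a $(1,0)$-word and a $(0,1)$-word. Taking
$i=j$, we see that the trivial braid is represented by a $(p,q)$-word
for all $p$ and $q$.

Name the lowest $2m$ strands $a_m,\dots,a_1,b_1,\dots,b_m$, from the
bottom up, and let
\[
\nu=S_{m,\,m+\lambda_1}\,S_{m-1,\,m-1+\lambda_2}\cdots S_{1,\,1+\lambda_m}.
\]
In $\nu$, the strand $a_i$ rises over $b_j$ once if $(i,j)\in\lambda$,
and there are no other crossings.

\begin{lemma}\label{realize}
If $(p,q)\in U_\lambda$, then $\nu$ is represented by a $(p,q)$-word.
\end{lemma}
\begin{proof}
We can always add letters $S$ and $Z$ by inserting trivial words, so it
is enough to use at most $p$ of the first and $q$ of the second. The
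case $p\geq m$ is clear. If $p<m$, then $\lambda_{p+1}\leq q$. Keep the
first $p$ factors of $\nu$. After them, the lowest strands are
$a_m,\dots,a_{p+1},b_1,\dots,b_{\lambda_{p+1}}$. For
$j=1,\dots,\lambda_{p+1}$ in turn, let $b_j$ fall under those $a_i$ with
$i>p$ and $(i,j)\in\lambda$. Each of these steps is one of the braids
$Z_{*,*}$. The result is the inverse of a positive permutation braid and
has the same permutation as $\nu$. So it equals $\nu$.
\end{proof}

Let $\rho$ be the positive permutation braid on the lowest $4m$ strands
that takes position $2i-1$ to $i$ and position $2i$ to $2m+i$, for
$1\leq i\leq2m$. Let $\rho'$ be the positive permutation braid with the
inverse permutation. Define
\[
A_1=\rho\,\nu\,\rho'\,\sigma_{4m+1}.
\]
This braid involves only the lowest $4m+2$ strands. Let $\rho''$ be the
positive permutation braid on these strands for which $A_1\rho''$ is
pure. For integers $M\geq1$ and $0\leq c<2(n-1)$, define
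\[
A_2=\rho''\,\sigma_1^{2c}\,\sigma_1\sigma_2\cdots\sigma_{n-1},\qquad
Q=\prod_{i\text{ odd}}\sigma_i^2\prod_{i\text{ even}}\sigma_i^2,
\]
\begin{equation}\label{beta}
\beta=Q^MA_1Q^MA_2.
\end{equation}
The permutation of $\beta$ is an $n$-cycle, so its closure is connected.
The braid $Q$ is pure, with $\theta_E(Q)=2$ for adjacent $E$ and
$\theta_E(Q)=0$ for distant $E$.

Regard \eqref{beta} as a word of length $\Lambda=2M+2$ in the letters
$Q,A_1,A_2$. Let $x_s$ be the product of its first $s$ letters, and
extend this to all $s\in\zed$ by the rule $x_{s+\Lambda}=\beta x_s$.
Thus
\[
x_s=Q^s\quad\text{and}\quad x_{M+1+s}=Q^MA_1Q^s
\qquad\text{for }0\leq s\leq M.
\]

Two families of pairs of strands will be important.

\smallskip
\noindent\textbf{Active pairs.} Keep the names $a_i$ and $b_j$ for the
strands of $A_1$ that enter $\nu$ under these names. They start and end
at odd positions, and no two of them cross in $\rho$ or $\rho'$. So, for
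$(i,j)\in\lambda$, the pair $\{a_i,b_j\}$ is distant at both ends of
$A_1$, it has crossing number $-1$ in $A_1$, and $a_i$ starts below
$b_j$.

\smallskip
\noindent\textbf{Idle pairs.} These are the $2m$ disjoint pairs
$\{a,a+2m\}$ with $4m+4\leq a\leq6m+3$. The braid $A_1$ does not touch
their strands. The braid $A_2$ lowers each of these strands by one
position, which still leaves it above position $4m+2$. So, for an idle
pair $E$ and $0\leq s\leq2\Lambda$, we have $\theta_E(x_s)=0$, and the
two strands are distant at the end of $x_s$.

\smallskip
From now on, a \emph{constant} is a number that depends only on
$\lambda$ and $m$. In particular, it does not depend on $M$ or $c$.

\begin{lemma}\label{axis}
There is a constant $\kappa$ such that, for all large $M$, the sequence
$(x_so)_{s\in\zed}$ is a $(\kappa,\kappa)$-quasi-geodesic in $X$. In
particular, $\beta$ is pseudo-Anosov.
\end{lemma}
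\begin{proof}
The braid $\sigma_i^2$ is the Dehn twist about the round curve enclosing
the punctures $i$ and $i+1$. So $Q$ is a product of two multitwists. The
$n-1$ curves fill the punctured disk, consecutive ones meet twice, and
the others are disjoint. In Thurston's construction \cite{Th}, $Q$
therefore has trace $2-16\cos^2(\pi/n)<-2$. Hence $Q$ is pseudo-Anosov.

Suppose that $gQ^ig^{-1}=Q^j\Delta^{2k}$ with $i\neq0$. Comparing
crossing numbers, we see that the permutation of $g$ preserves the
partition of all pairs into adjacent and distant ones. These two classes
have different sizes, so it preserves each of them. It is thus the
identity or the reversal of $\{1,\dots,n\}$. The permutation of $A_1$
fixes $n$ and is not the identity, and that of $A_2$ takes $n$ to $n-1$.
So $g$ is neither $A_1$ nor $A_2$.

By (C1) and (C2), for $g=A_1$ or $A_2$, the two halves of the sequence
\[
\dots,\;Q^{-2}o,\;Q^{-1}o,\;o,\;go,\;gQo,\;gQ^2o,\;\dots
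\]
are quasi-geodesic rays with different limits in $\partial X$. So this
sequence is a quasi-geodesic. Only finitely many braids $g$ occur as $c$
varies. Any $M$ consecutive steps of $(x_so)$ form a translate of a part
of one of these sequences, and (C3) gives the first statement. The
second follows from (C1), since $\beta^jo=x_{j\Lambda}o$.
\end{proof}

\section{Words for the Conjugates of $\beta$}\label{conjugates}

\begin{definition}
A braid $h$ is \emph{level} if $\theta_E(h)$ has the same value for all
distant pairs $E$. This value is the \emph{height} of $h$.
\end{definition}

\begin{lemma}\label{level}
If $j\geq1$ and $h^{-1}Q^jh$ is positive, then $h$ is level.
\end{lemma}
\begin{proof}
Multiplying by a power of $\Delta^2$, we may assume that $h$ is
positive. Write $h=h_1\cdots h_l$, where
$h_i=\Delta\wedge(h_i\cdots h_l)$. Put $u_0=Q^j$ and
$u_i=h_i^{-1}u_{i-1}h_i$.

First, every $u_i$ is positive. This is the argument of E. Elrifai and
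H. Morton \cite{EM}. Suppose that $u_{i-1}$ is positive, and let
$h'=h_i\cdots h_l$. Since $u_{i-1}h'=h'u_l$ and $u_l$ is positive, we
have $h_i\preceq u_{i-1}h'$. Also
$h_i\preceq\Delta\preceq u_{i-1}\Delta$. So
$h_i\preceq u_{i-1}(h'\wedge\Delta)=u_{i-1}h_i$, which says that $u_i$
is positive.

Label the strands of the pure braid $u_i$ by following the strands of
$h_1\cdots h_i$. With these labels, $u_i$ has the same crossing numbers
as $Q^j$. So, in a positive word for $u_i$, two strands cross if and
only if their labels are adjacent. For $a\leq b-2$, the strands $a$ and
$b$ therefore keep a fixed vertical order, which we record by a sign
$\epsilon(a,b)$.

At a moment when the strands $b$ and $b+1$ cross, the strand $a$ lies on
the same side of both. So $\epsilon(a,b)=\epsilon(a,b+1)$ if $b<n$. At a
moment when $a-1$ and $a$ cross, the strand $b$ lies on the same side of
both. So $\epsilon(a,b)=\epsilon(a-1,b)$ if $a>1$. Hence all the signs
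are equal to $\epsilon(1,n)$.

This shows that, at the end of $h_1\cdots h_i$, the distant pairs are
either all in their original order or all in the opposite order. Two
strands cross once in the permutation braid $h_i$ if it changes their
order, and otherwise they do not cross. So each $h_i$ adds the same
amount to the crossing number of every distant pair.
\end{proof}

Now let $W$ be a $(p,q)$-word with $p+q\leq2m$ that represents
$\gamma^{-1}\beta\gamma$ for some $\gamma\in\B_n$. Its length is
$T=w(\beta)+n(p+q)$, so
\begin{equation}\label{length}
T\leq C_1M
\end{equation}
for a constant $C_1$. For $0\leq t\leq T$, let $g_t$ be $\gamma$ times
the product of the first $t$ letters of $W$. Then $g_T=\beta g_0$, and
we extend $g_t$ to all $t\in\zed$ by the rule $g_{t+T}=\beta g_t$. The
steps $g_t^{-1}g_{t+1}$ are the letters of $W$, repeated periodically.
So any time interval of length at most $T$ contains at most $p$ letters
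$S$ and at most $q$ letters $Z$.

The next proposition says that the path $g_t$ meets each of the two
factors $Q^M$ of $\beta$, up to a level braid. The first two steps of
its proof are a form of the contraction property of pseudo-Anosov axes;
compare \cite{Beh,Si}.

\begin{proposition}\label{pin}
If $M$ is larger than a constant, then, for all $W$ and $\gamma$ as
above, there are times $t_1\leq t_2\leq t_1+T$, integers
$0\leq s_1,s_2\leq M$ and level braids $h_1,h_2$ such that
\[
g_{t_1}=Q^{s_1}h_1,\qquad g_{t_2}=Q^MA_1Q^{s_2}h_2.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: passage times.} Apply (C4) to the quasi-geodesic
$(x_so)$ of Lemma \ref{axis}. This gives a constant $R$ and a projection
$\pi$, which satisfies $\pi(\beta y)=\pi(y)+\Lambda$. Put
$f(t)=\pi(g_to)$. Then $f(t+T)=f(t)+\Lambda$. There are only $n+1$
letters, so $|f(t+1)-f(t)|\leq C_2$ for a constant integer $C_2$. Define
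\[
\tau(s)=\min\{t~|~f(t)\geq s\}.
\]
The function $\tau$ is non-decreasing, and
\begin{equation}\label{tau}
\tau(s+\Lambda)=\tau(s)+T,\qquad s\leq f(\tau(s))\leq s+C_2.
\end{equation}

Let $N$ be given by (C2) for $Q$ and the distance $2R$. Put
$D=C_2+2R+N$, and assume $M\geq D$. Fix $s_*\in\{0,M+1\}$, and consider
the indices $s=s_*+jD$ with $j\geq0$ and $s+D\leq s_*+M$. There are at
least $M/(2D)$ of them. Call such an index \emph{quick} if
\[
\tau(s+D)-\tau(s)\leq4C_1D.
\]
The differences $\tau(s+D)-\tau(s)$ add up to at most $T$. So, by
\eqref{length}, at least $M/(4D)$ of the indices are quick.

\smallskip
\noindent\textbf{Step 2: finitely many offsets.} We claim that there is
a finite set $F\subset\B_n$, depending only on $\lambda$ and $m$, such
that
\begin{equation}\label{offset}
g_{\tau(s)}\in x_s\,F\,\langle\Delta^2\rangle
\qquad\text{for every quick }s.
\end{equation}
Let $h=x_s^{-1}g_{\tau(s)}$ and $v=g_{\tau(s)}^{-1}g_{\tau(s+D)}$. Since
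$s$ is quick, $v$ belongs to a fixed finite set. Choose once and for all
a geodesic $[o,vo]$ for each $v$ in this set. Put $e=C_2+R$. By
\eqref{tau} and (C4), the geodesic $g_{\tau(s)}[o,vo]$ passes within $R$
of $x_{s+e}o$ and of $x_{s+e+N}o$. These points are $x_sQ^eo$ and
$x_sQ^{e+N}o$. So there are vertices $y,y'$ of $[o,vo]$ with
\[
d(hy,Q^eo)\leq R,\qquad d(hy',Q^{e+N}o)\leq R.
\]
There are only finitely many possible pairs $(y,y')$. If $h$ and $h'$
satisfy these inequalities for the same pair, then
$Q^{-e}h'h^{-1}Q^e$ moves both $o$ and $Q^No$ by at most $2R$. By (C2),
this leaves finitely many possibilities for $h'$ modulo $\Delta^2$. The
claim follows.

\smallskip
\noindent\textbf{Step 3: a positive subword.} Fix an idle pair $E$. Let
$s_0$ be the least quick index, and put $t_0=\tau(s_0)$. By
\eqref{offset}, there are $h\in F$ and $k\in\zed$ with
\[
g_{t_0}=x_{s_0}h\Delta^{2k},\qquad
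g_{t_0+T}=x_{s_0+\Lambda}h\Delta^{2k}.
\]
We have $\theta_E(x_{s_0})=\theta_E(x_{s_0+\Lambda})=0$. So
$\theta_E(g_{t_0+T})-\theta_E(g_{t_0})$ is a difference of two crossing
numbers of $h$, and is bounded by a constant. Between the times $t_0$
and $t_0+T$, the two strands of $E$ cross negatively at most
$p+q\leq2m$ times. So the number of their positive crossings is also
bounded by a constant. Call a letter in this time interval \emph{bad} if
it is $S$ or $Z$, or if the strands of $E$ cross in it. There are at
most $C_3$ bad letters, where $C_3$ is a constant.

For every quick $s$, the time $\tau(s)$ lies in $[t_0,t_0+T]$. Assume
that $M/(4D)>|F|(C_3+1)$. Then some $C_3+2$ quick indices have the same
element of $F$ in \eqref{offset}. Two of them, say $s<s'$, have no bad
letter between $\tau(s)$ and $\tau(s')$. Write
\[
g_{\tau(s)}=x_sh\Delta^{2k},\qquad g_{\tau(s')}=x_{s'}h\Delta^{2k'}.
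\]
Here $x_{s'}=x_sQ^{s'-s}$, the braid $Q$ is pure, and
$\theta_E(x_s)=\theta_E(x_{s'})=0$. So $\theta_E$ changes by $2(k'-k)$
between the two times. As there is no bad letter between them, $k'=k$,
and
\[
g_{\tau(s)}^{-1}g_{\tau(s')}=h^{-1}Q^{s'-s}h
\]
is positive. By Lemma \ref{level}, $h$ is level, and so is
$h\Delta^{2k}$.

Carry this out for $s_*=0$ and for $s_*=M+1$, and let $t_1$ and $t_2$ be
the resulting times $\tau(s)$. The two indices $s$ differ by less than
$\Lambda$, so \eqref{tau} gives $t_1\leq t_2\leq t_1+T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{braids}]
Let $\beta$ be the braid \eqref{beta}, with $M$ large enough for Lemma
\ref{axis} and Proposition \ref{pin}. It is pseudo-Anosov and has
connected closure. Its writhe is $4(n-1)M+2c$ plus a constant, and is
congruent to $n-1$ modulo $2$ because its permutation is an $n$-cycle.
So all sufficiently large writhes of this parity occur. Every factor of
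$\beta$ other than $\nu$ is positive, and Lemma \ref{realize} gives
$U_\lambda\subset U(\beta)$.

Suppose that $(p,q)\in U(\beta)$ and $(p+1,q+1)\in\lambda$. Then
$p+q\leq2m-2$. Choose a $(p,q)$-word $W$ for a conjugate of $\beta$, and
apply Proposition \ref{pin}. Let $k_1$ and $k_2$ be the heights of $h_1$
and $h_2$.

We first show that $k_1=k_2$. Since $g_{t_1+T}=\beta Q^{s_1}h_1$, every
idle pair $E$ satisfies
\[
\theta_E(g_{t_1})=k_1,\qquad\theta_E(g_{t_2})=k_2,\qquad
\theta_E(g_{t_1+T})=k_1.
\]
If $k_1\neq k_2$, then every idle pair has a negative crossing between
the times $t_1$ and $t_1+T$. A negative crossing occurs in a letter $S$
or $Z$ and involves the moving strand of that letter. The $2m$ idle
pairs are disjoint, so they need $2m$ different letters. This
contradicts $p+q\leq2m-2$. Write $k=k_1=k_2$.

Now let $(i,j)\in\lambda$, and let $E$ be the active pair
$\{a_i,b_j\}$. It is distant at both ends of $A_1$, so
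\[
\theta_E(g_{t_1})=k,\qquad\theta_E(g_{t_2})=k-1.
\]
Each letter changes $\theta_E$ by at most $1$. So some letter between
$t_1$ and $t_2$ changes it from $k$ to $k-1$.

Suppose that $k$ is even. Just before this letter, $a_i$ lies below
$b_j$. So $a_i$ rises and $b_j$ falls at the crossing. The letter is
therefore either an $S$ with moving strand $a_i$, or a $Z$ with moving
strand $b_j$. There are at most $p$ letters $S$ and $q$ letters $Z$
between $t_1$ and $t_2$. Hence $\lambda$ is covered by $p$ rows and $q$
columns.

If $k$ is odd, then the roles of $a_i$ and $b_j$ are exchanged, and
$\lambda$ is covered by $q$ rows and $p$ columns. Since $\lambda$ is
symmetric, it is again covered by $p$ rows and $q$ columns.

But $\lambda$ contains a rectangle with $p+1$ rows and $q+1$ columns,
and such a rectangle cannot be covered by $p$ rows and $q$ columns. This
contradiction shows that $U(\beta)=U_\lambda$.
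\end{proof}

\end{document}
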